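\documentclass{amsart}

\usepackage{amssymb, amsthm}

\newcommand{\ch}{\mathsf{CH}}
\newcommand{\gch}{\mathsf{GCH}}
\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\oca}{\mathsf{OCA}_{ARS}}
\newcommand{\ma}{\mathsf{MA}}
\newcommand{\fa}{\mathsf{FA}}
\newcommand{\ps}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sy}{\mathbb{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\res}{\restriction}
\newcommand{\seq}{\subseteq}
\newcommand{\bsl}{\setminus}
\newcommand{\es}{\emptyset}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\ot}{\operatorname{ot}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Fn}{\operatorname{Fn}}
\newcommand{\Pat}{\operatorname{Pat}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
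\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{assumption}[definition]{Assumption}

\begin{document}

\title[Open Colorings and the Possible Values of the Continuum]{Abraham-Rubin-Shelah Open Colorings and the Possible Values of the Continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Gilton and Neeman proved that the Abraham-Rubin-Shelah Open Coloring Axiom is consistent with $2^{\aleph_0}=\aleph_3$. We show that the axiom places no upper bound on the continuum. If $V=L$ and $\ka$ is any cardinal of cofinality at least $\om_2$, then there is a cofinality-preserving extension in which the axiom holds, $2^{\aleph_0}=\ka$, and Martin's Axiom holds for all c.c.c.\ posets of size $\aleph_1$. We also show that the restriction on the cofinality is necessary. The proof constructs preassignments of colors for many colorings at once, by a compactness argument which works in models where the $\ch$ fails, and it uses a generic function on $\om_2$ to decide which of them to force with.
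\end{abstract}

\maketitle

\section{Introduction}

Sierpi\'nski showed that Ramsey's Theorem does not carry over from $\om$ to $\om_1$. His counterexample is built from a well-ordering of a set of reals, and so one may hope to recover a Ramsey theorem for $\om_1$ by admitting only colorings which respect a second countable topology. Abraham, Rubin, and Shelah (\cite{ARS}), building on \cite{AS}, proved the consistency of the following strong statement of this kind.

\begin{definition} An \emph{open coloring} is a function $\chi:[\om_1]^2\to 2$ which is continuous with respect to some second countable, Hausdorff topology on $\om_1$. A set $H$ is \emph{homogeneous} for $\chi$ if $\chi$ is constant on $[H]^2$. The axiom $\oca$ asserts that for every open coloring, $\om_1$ is the union of countably many homogeneous sets.
\end{definition}

The axiom refutes the $\ch$, and in the models of \cite{ARS} which satisfy it the continuum is $\aleph_2$. In the presence of certain other axioms no other value is possible. It is shown in \cite{ARS} that $\oca+\ma$ implies $2^{\aleph_0}=\aleph_2$, and Moore (\cite{Moore}) drew the same conclusion from the conjunction of $\oca$ with Todor\v{c}evi\'c's Open Coloring Axiom (\cite{Todorcevic}). Neeman (\cite{Neeman}) has shown that the restriction of Todor\v{c}evi\'c's axiom to spaces smaller than the continuum is consistent with arbitrarily large values of the continuum.

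For $\oca$ on its own, Gilton and Neeman (\cite{GN}) answered a question from \cite{ARS} by building a model in which the axiom holds and $2^{\aleph_0}=\aleph_3$. They also arranged for $\fa(\aleph_2,\mathrm{Knaster}(\aleph_1))$ to hold. Here $\fa(\lambda,\Gamma(\aleph_1))$ says that for every poset in the class $\Gamma$ of size at most $\aleph_1$, any $\lambda$ dense sets are met by a filter. To our knowledge, $\aleph_3$ is the largest value of the continuum that has been obtained together with $\oca$.

Our main result is the following.

\begin{theorem}\label{theorem:main} Assume $V=L$, and let $\ka$ be a cardinal with $\cf(\ka)\geq\om_2$. Then there is a cofinality-preserving forcing extension in which
\begin{enumerate}
\item $\oca$ holds;
\item $2^{\aleph_0}=2^{\aleph_1}=\ka$; and
\item $\fa(\lambda,\mathrm{c.c.c.}(\aleph_1))$ holds for every $\lambda<\ka$. In particular, $\ma_{\aleph_1}$ holds.
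\end{enumerate}
If $\ka<\aleph_{\om_1}$, then it is enough to assume the $\gch$ in place of $V=L$.
\end{theorem}

Thus, relative to $\zfc$, the theory $\oca+\ma_{\aleph_1}$ is consistent with the continuum being $\aleph_4$, or $\aleph_{\om+1}$, or $\aleph_{\om_2}$. For $\ka>\aleph_2$, the bound on the size of the posets in (3) cannot be dropped, by the theorem of \cite{ARS} quoted above. The assumption on $\ka$ cannot be weakened either:

\begin{theorem}\label{theorem:cof} $\oca$ implies that $\cf(2^{\aleph_0})\geq\om_2$.
\end{theorem}

We now describe the method. To split $\om_1$ into homogeneous sets by c.c.c.\ forcing, one first fixes a \emph{preassignment}, which tells each point the color of the homogeneous set that will contain it. In \cite{ARS} the preassignment is found by a diagonalization under the $\ch$. Gilton and Neeman work with an iteration in which each coordinate remembers only $\aleph_1$ earlier ones. They construct a single name for a preassignment over a small poset, and the name is symmetric enough to be reused on many overlapping copies of that poset. Their construction is an induction which depends on the fact that any two copies overlap in an initial segment.

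We keep several ingredients of \cite{GN}: restricted memory, the counting of isomorphism types of countably generated pieces of an iteration, and the division of $\om_1$ into countable slices, which goes back to \cite{ARS}. However, we do not use symmetric names. We consider iterations which may have $\ka$ coordinates but are \emph{small}, in the sense that they are covered by pieces of only $\aleph_1$ isomorphism types. In the extension by such an iteration, we obtain preassignments for all copies of a given coloring at once from Tychonoff's theorem. We have no control over the names for these preassignments, and forcing with all of them could destroy smallness. But the names fall into only $\aleph_2$ types, and forcing with those of a single type preserves smallness. We let a generic function from $\om_2$ to $\om_2$ choose the type at each of $\om_2$ stages. By density, every coloring is treated at some stage.

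The paper is organized as follows. Section 2 defines small iterations in terms of a structure on $\ka$ which we call an \emph{atlas}. Section 3 constructs the preassignments. Section 4 builds the model, given an atlas. In Section 5 we construct atlases and finish the proof of Theorem \ref{theorem:main}. Fine structure is used only there, and only when $\ka>\aleph_{\om_1}$. Section 6 contains the proof of Theorem \ref{theorem:cof}.

\section{Atlases and Small Systems}

\subsection{Notation and Conventions}

The image of a set $A$ under a function $f$ is written $f[A]$, and $\Fn(X)$ is the set of finite partial functions from $X$ to $\om_1$. Forcing notions are preorders, and products of them have finite support. We regard colorings, preorders on $\om_1$, $\om_1$-sequences of subsets of $\om_1$, and similar objects as subsets of $\om_1$, by a fixed coding. A name for a subset of a ground model set is always taken to be a nice name.

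\subsection{Atlases}

The \emph{overlap} of two injections $e,e':\om_1\to\ka$ is the set
$$
o(e,e'):=\{(s,t)\in\om_1\times\om_1: e(s)=e'(t)\}.
$$

\begin{definition}\label{def:atlas} An \emph{atlas} on $\ka$ is a set $\mathcal{A}$ of injections from $\om_1$ to $\ka$, called \emph{charts}, together with a function $\tp:\mathcal{A}\to\om_2$, such that the following hold, where $O_{ij}:=\{o(e,e'):\tp(e)=i\text{ and }\tp(e')=j\}$:
\begin{enumerate}
\item (Covering) every subset of $\ka$ of size at most $\aleph_1$ is contained in the range of a chart;
\item (Counting) $|O_{ij}|\leq\aleph_1$ for all $i,j<\om_2$;
\item (Finiteness) for all $i,j<\om_2$, there are no $o_n\in O_{ij}$ and $v_n\in\om_1\times\om_1$, for $n<\om$, such that $v_n\notin o_n$ for all $n$ and $v_n\in o_m$ whenever $m<n$.
\end{enumerate}
\end{definition}

From now until the end of Section 4 we work under the following hypothesis.

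\begin{assumption}\label{assumption} The $\ch$ holds, $2^{\aleph_1}=\aleph_2$, $\ka$ is an infinite cardinal with $\ka^{\aleph_1}=\ka$, and $(\mathcal{A},\tp)$ is an atlas on $\ka$.
\end{assumption}

Finiteness will be applied through the next lemma. Say that $\la v_a:a<h\ra$ \emph{avoids} $\la o_a:a<h\ra$ if $v_a\notin o_a$ for every $a<h$.

\begin{lemma}\label{lemma:finite} Let $h<\om$, let $i_a,j_a<\om_2$ for $a<h$, and let $W\seq\prod_{a<h}O_{i_aj_a}$. Then there is a finite $W_0\seq W$ such that every element of $(\om_1\times\om_1)^h$ which avoids some member of $W$ avoids some member of $W_0$.
\end{lemma}
\begin{proof} Otherwise we can recursively choose $o^n\in W$ and $v^n$ so that $v^n$ avoids $o^n$ but avoids no $o^m$ with $m<n$. For each pair $m<n$ there is then some $a<h$ with $v^n_a\in o^m_a$. By Ramsey's Theorem, a single $a$ works for all pairs from an infinite set. This contradicts Finiteness for $O_{i_aj_a}$.
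\end{proof}

\subsection{Systems and Their Basic Properties}

We use a version of the restricted memory iterations of Shelah (\cite{Shelah}; see also \cite{GN}). All iterands have underlying set $\om_1$, and so every finite partial function into $\om_1$ can serve as a condition.

\begin{definition}\label{def:system} A \emph{system} $\sy$ consists of a set $D$ of ordinals, called its \emph{domain}, and for each $\xi\in D$ a set $b(\xi)\seq D$ of size at most $\aleph_1$ and a set $R_\xi\seq\Fn(b(\xi))\times\om_1\times\om_1$, subject to the two requirements below. A set $B\seq D$ is \emph{closed} if $b(\xi)\seq B$ for all $\xi\in B$. For closed $B$, we let $\ps(B)$ be $\Fn(B)$ with the relation
$$
q\leq p\iff\dom(p)\seq\dom(q)\text{ and }(q\res b(\xi),q(\xi),p(\xi))\in R_\xi\text{ for all }\xi\in\dom(p).
$$
The requirements are:
\begin{enumerate}
\item the relation $\zeta\in b(\xi)$ is transitive and well-founded;
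\item for each $\xi\in D$, $\ps(b(\xi))$ is a preorder, and there is a $\ps(b(\xi))$-name $\dot{\Q}_\xi$ for a preorder on $\om_1$ such that $R_\xi=\{(r,s,t):r\Vdash s\leq_{\dot{\Q}_\xi}t\}$.
\end{enumerate}
We write $\ps_\sy$ for $\ps(D)$, and we call $\sy$ c.c.c.\ if $\ps_\sy$ is. The restriction $\sy\res B$ to a closed set $B$ is again a system, and we say that $\sy$ is an \emph{extension} of $\sy\res B$.
\end{definition}

By (2), $\ps_\sy$ is a preorder in which $q\supseteq p$ implies $q\leq p$. In particular, finitely many conditions whose union is a function have a common extension. An injection $\si$ from $D$ into the ordinals carries $\sy$ to an isomorphic system $\si(\sy)$. We also write $\si$ for the induced maps on conditions and names.

\begin{lemma}\label{lemma:basic} Let $\sy$ be a system with domain $D$.
\begin{enumerate}
\item If $B$ is closed, then $\ps(B)$ is a complete subposet of $\ps_\sy$, and every extension of $p\res B$ in $\ps(B)$ is compatible with $p$.
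\item If $B\seq B'$ are closed and $b(\xi)\seq B$ for all $\xi\in B'\bsl B$, then $\ps(B')$ is isomorphic to a dense subset of $\ps(B)\ast\prod_{\xi\in B'\bsl B}\dot{\Q}_\xi$.
\item If every finite subset of $D$ is contained in a closed $B$ such that $\ps(B)$ is c.c.c., then $\sy$ is c.c.c.
\item If $\sy$ is c.c.c., then every $\ps_\sy$-name for a subset of $\om_1$ is a $\ps(B)$-name for some closed $B$ of size at most $\aleph_1$.
\end{enumerate}
\end{lemma}
\begin{proof} Restriction to $B$ preserves the order, and if $q\in\ps(B)$ extends $p\res B$, then $q\cup p\res(D\bsl B)$ extends both $p$ and $q$. This gives (1). For (2), send $p$ to the pair consisting of $p\res B$ and the check name for $p\res(B'\bsl B)$.

For (3), take uncountably many conditions whose domains form a $\Delta$-system, and a closed $B$ containing the root such that $\ps(B)$ is c.c.c. Two of the conditions, $p$ and $p'$, have restrictions to $B$ with a common extension $q\in\ps(B)$. Then $q\cup p\res(D\bsl B)\cup p'\res(D\bsl B)$ extends both.

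For (4), the conditions occurring in the name have their domains in a set $X$ of size at most $\aleph_1$, and $X\cup\bigcup_{\xi\in X}b(\xi)$ is closed.
\end{proof}

By (1), if a statement about $\ps(B)$-names is absolute between the extensions by $\ps(B)$ and by $\ps_\sy$, then $p$ forces it in $\ps_\sy$ iff $p\res B$ forces it in $\ps(B)$.

\begin{remark}\label{remark:append} Let $\sy$ be c.c.c., and let $\la\dot{\Q}_\eta:\eta\in I\ra$ be $\ps_\sy$-names for preorders on $\om_1$. We may add one new coordinate for each $\eta$, with memory given by Lemma \ref{lemma:basic}(4). By Lemma \ref{lemma:basic}(2), the result is an extension of $\sy$ whose poset is equivalent to $\ps_\sy\ast\prod_{\eta\in I}\dot{\Q}_\eta$. We say that it is obtained by \emph{appending} this product. By Lemma \ref{lemma:basic}(3), the union of a well-ordered chain of c.c.c.\ systems, each extending the earlier ones, is a c.c.c.\ system.
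\end{remark}

\begin{definition}\label{def:small} Let $\sy$ be a system with domain $D\seq\ka$. A \emph{patch} of $\sy$ is a pair $(e,B)$, where $e$ is a chart and $B\seq D\cap\ran(e)$ is closed. We say that the patch \emph{covers} the elements of $B$. Its \emph{type} is the pair $(\tp(e),e^{-1}(\sy\res B))$.

The system $\sy$ is \emph{small} if there is a set $T$ of at most $\aleph_1$ types such that every element of $D$ is covered by a patch whose type is in $T$.
\end{definition}

Types are elements of $H(\om_2)$, so there are at most $\aleph_2$ of them. A system has at most $\ka$ patches. A patch of $\sy$ remains a patch, with the same type, in any extension of $\sy$ with domain contained in $\ka$. Finally, by Covering, the set $B$ in Lemma \ref{lemma:basic}(4) belongs to some patch $(e,B)$.

\section{Constructing Many Preassignments at Once}

It is convenient to replace the topology by a sequence of reals. From now on, a \emph{coloring} is a pair $(x,\chi)$, with $x:\om_1\to 2^\om$ and $\chi:[\om_1]^2\to 2$, such that every pair $\mu\neq\nu$ is \emph{settled} by some $n<\om$. This means that whenever $x(\mu')\res n=x(\mu)\res n$ and $x(\nu')\res n=x(\nu)\res n$, we have $\mu'\neq\nu'$ and $\chi(\mu',\nu')=\chi(\mu,\nu)$. Every open coloring $\chi$ is part of such a pair: let $x(\nu)$ record which members of a countable basis contain $\nu$.

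For $f:\om_1\to 2$, let $\Q(\chi,f)$ consist of the finite partial functions $q$ from $\om_1$ to $\om$ such that
$$
\mu\neq\nu\text{ and }q(\mu)=q(\nu)\implies\chi(\mu,\nu)=f(\mu)=f(\nu),
$$
ordered by reverse inclusion. This is the poset of \cite{ARS}, up to presentation. It has size $\aleph_1$, and it adds a function from $\om_1$ to $\om$ whose fibers are homogeneous.

Throughout this section we fix a small c.c.c.\ system $\sy$, and we write $\ps$ for $\ps_\sy$. We also fix the type $\tau=(i,\mathbb{T})$ of some patch of $\sy$ and a $\ps_{\mathbb{T}}$-name $(\dot{x},\dot{\chi})$ for a coloring. Let $I$ be the set of all patches of $\sy$ of type $\tau$. For $\eta=(e,B)\in I$, let $(\dot{x}_\eta,\dot{\chi}_\eta)$ be the $\ps(B)$-name $(e(\dot{x}),e(\dot{\chi}))$. We drop the dots to denote interpretations. The goal of the section is the following.

\begin{proposition}\label{prop:preassign} If $G$ is generic for $\ps$, then in $V[G]$ there is a function $f:I\times\om_1\to 2$ such that $\prod_{\eta\in I}\Q(\chi_\eta,f(\eta,\cdot))$ is c.c.c.
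\end{proposition}

\subsection{Counting and Reflecting Configurations}

Fix a set $T$ of types which witnesses that $\sy$ is small, with $\tau\in T$.

\begin{definition} A \emph{configuration} is a sequence $c=\la c_m:m<\om\ra$ in $V$ of patches of $\sy$ with types in $T$. We write $c_m=(e^c_m,B^c_m)$ and $B^c:=\bigcup_m B^c_m$. Two configurations $c$ and $d$ are \emph{equivalent}, written $c\sim d$, if for all $m,m'<\om$, the patches $c_m$ and $d_m$ have the same type and $o(e^c_m,e^c_{m'})=o(e^d_m,e^d_{m'})$.
\end{definition}

Suppose that $c\sim d$. Because the overlaps agree, the rule $\si_{cd}(e^c_m(s)):=e^d_m(s)$ defines an injection on $\bigcup_m\ran(e^c_m)$. Because the types agree, $\si_{cd}$ carries $\sy\res B^c_m$ to $\sy\res B^d_m$ for each $m$, and hence it carries $\sy\res B^c$ to $\sy\res B^d$. If $c_m\in I$, then $\si_{cd}$ sends $(\dot{x}_{c_m},\dot{\chi}_{c_m})$ to $(\dot{x}_{d_m},\dot{\chi}_{d_m})$. Also, $\si_{dd'}\circ\si_{cd}=\si_{cd'}$.

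Fix a large regular $\theta$ and a continuous $\in$-chain $\la M_\ga:\ga<\om_1\ra$ of countable elementary submodels of $H(\theta)$, with $\mathcal{A},\tp,\sy,T,\tau,\dot{x},\dot{\chi}\in M_0$. Set $M:=\bigcup_\ga M_\ga$ and $\de_\ga:=M_\ga\cap\om_1$. The $\ga$th \emph{slice} is $Z_\ga:=[\de_\ga,\de_{\ga+1})$.

\begin{lemma}\label{lemma:count} Every configuration is equivalent to one in $M$. If $d\in M$ is a configuration, then every $\ps(B^d)$-name for a subset of $V_\om$ is in $M$.
\end{lemma}
\begin{proof} By Counting and since $|T|\leq\aleph_1$, the relation $\sim$ has at most $\aleph_1^{\aleph_0}=\aleph_1$ classes. Since $\ps(B^d)$ is c.c.c.\ and has size at most $\aleph_1$, it has at most $\aleph_1$ nice names for subsets of $V_\om$. Both claims now follow from elementarity and the fact that $\om_1\seq M$.
\end{proof}

Finitely many configurations may each have a copy in $M_\ga$, while the way in which they overlap one another is unknown to $M_\ga$. The next lemma replaces them with configurations in $M_\ga$ and keeps as much of their joint behavior as we need. The condition $r$ in it need not belong to $M_\ga$.

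\begin{lemma}\label{lemma:reflect}\emph{(Reflection Lemma)} Let $c^0,\dots,c^{n-1}$ be configurations, each equivalent to one in $M_\ga$. Let $k<\om$ and $r\in\ps$. Then there are configurations $d^l\in M_\ga$ with $d^l\sim c^l$, for $l<n$, such that
\begin{enumerate}
\item for $l,l'<n$ and $m,m'<k$, if $c^l_m=c^{l'}_{m'}$ then $d^l_m=d^{l'}_{m'}$; and
\item the conditions $\si_{c^ld^l}(r\res B^{c^l})$, for $l<n$, have a common extension in $\ps$.
\end{enumerate}
\end{lemma}
\begin{proof} Let $\mathcal{W}$ be the set of all sequences $\vec{d}=\la d^l:l<n\ra$ of configurations which satisfy (1) and have $d^l\sim c^l$ for all $l$. This set is definable from representatives in $M_\ga$ of the classes of the $c^l$, together with a finite list of equations. Thus $\mathcal{W}\in M_\ga$. Note that $\vec{c}\in\mathcal{W}$.

For each $l<n$ and $\zeta\in\dom(r)\cap B^{c^l}$, choose $m(l,\zeta)<\om$ and $s(l,\zeta)<\om_1$ with
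$$
e^{c^l}_{m(l,\zeta)}(s(l,\zeta))=\zeta.
$$
Enumerate by $a<h$ the finitely many quadruples $(l,\zeta,l',\zeta')$ formed from two such pairs with $\zeta\neq\zeta'$. If $(l,\zeta,l',\zeta')$ is the $a$th quadruple and $\vec{d}\in\mathcal{W}$, set
$$
v_a:=(s(l,\zeta),s(l',\zeta'))\quad\text{and}\quad o_a(\vec{d}):=o\big(e^{d^l}_{m(l,\zeta)},e^{d^{l'}}_{m(l',\zeta')}\big).
$$
Then $\la v_a:a<h\ra$ avoids $\la o_a(\vec{c}):a<h\ra$.

For fixed $a$, all the sets $o_a(\vec{d})$ lie in a single $O_{ij}$. The map $\vec{d}\mapsto\la o_a(\vec{d}):a<h\ra$ is defined from $\mathcal{W}$ and finitely many integers, so it is in $M_\ga$. Apply Lemma \ref{lemma:finite} to its range. By elementarity, the finite set given by that lemma can be taken to be the image of a finite $\mathcal{W}_0\seq\mathcal{W}$ with $\mathcal{W}_0\in M_\ga$, and then $\mathcal{W}_0\seq M_\ga$. Hence there is $\vec{d}\in\mathcal{W}\cap M_\ga$ such that $v_a\notin o_a(\vec{d})$ for all $a<h$.

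This says that for $\zeta\in\dom(r)\cap B^{c^l}$ and $\zeta'\in\dom(r)\cap B^{c^{l'}}$, we can have $\si_{c^ld^l}(\zeta)=\si_{c^{l'}d^{l'}}(\zeta')$ only if $\zeta=\zeta'$. In that case both of the corresponding conditions in (2) take the value $r(\zeta)$ at this coordinate. So the union of the conditions in (2) is a function, and it is the required common extension.
\end{proof}

\subsection{Preassignments on a Single Slice}

We now list the requirements that the preassignments must meet on $Z_\ga$, and we show that they can all be met together.

\begin{definition}\label{def:test} A \emph{$\ga$-test} is a triple $(c,u,\dot{U})$ in $V$ such that $c$ is a configuration, $u\seq\om$ is finite, $c_m\in I$ for all $m\in u$, $\dot{U}$ is a $\ps(B^c)$-name for a set of functions from $u$ to $\om_1$, and for some $d\sim c$, both $d$ and $\si_{cd}(\dot{U})$ belong to $M_\ga$.

In an extension by $\ps$, we say that $y,y':u\to\om_1$ \emph{realize} $\ep\in 2^u$ at $c$ if for all $m\in u$,
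$$
y(m)\neq y'(m)\quad\text{and}\quad\chi_{c_m}(y(m),y'(m))=\ep(m).
$$
We let $\Pat_c(U)$ be the set of all $\ep\in 2^u$ which are realized at $c$ by some $y,y'\in U$. A function $f:I\times Z_\ga\to 2$ \emph{passes} the test if for every $y\in U$ with $\ran(y)\seq Z_\ga$,
$$
\la f(c_m,y(m)):m\in u\ra\in\Pat_c(U).
$$
\end{definition}

If $(c,u,\dot{U})$ is a $\ga$-test, as witnessed by $d$, then $\si_{cd'}(\dot{U})\in M_\ga$ for \emph{every} $d'\sim c$ in $M_\ga$, because $\si_{dd'}\in M_\ga$.

\begin{lemma}\label{lemma:slice} Let $G$ be generic for $\ps$, and let $\ga<\om_1$. In $V[G]$ there is a function $f:I\times Z_\ga\to 2$ which passes all $\ga$-tests.
\end{lemma}
\begin{proof} The requirement imposed by one test and one $y$ mentions only finitely many values of $f$. By the compactness of $2^{I\times Z_\ga}$ in $V[G]$, it suffices to meet finitely many requirements. So for $l<n$, let $(c^l,u^l,\dot{U}^l)$ be a $\ga$-test, let $y^l\in U^l$ have range in $Z_\ga$, and set $E^l:=\Pat_{c^l}(U^l)$. We must prove:
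\begin{enumerate}
\item[$(*)$] there is a function $f$ on $\{(c^l_m,y^l(m)):l<n,\ m\in u^l\}$ such that for all $l<n$, $\la f(c^l_m,y^l(m)):m\in u^l\ra\in E^l$.
\end{enumerate}
This is a finite combinatorial statement about objects of $V$, so we may verify it in any generic extension of $V$.

Choose $r\in G$ which forces, for each $l$, that $y^l\in\dot{U}^l$ and $\Pat_{c^l}(\dot{U}^l)=E^l$. The $l$th of these statements is absolute and involves only $\ps(B^{c^l})$-names. It is therefore forced by $r\res B^{c^l}$ in $\ps(B^{c^l})$. Apply Lemma \ref{lemma:reflect} in $V$, with $k$ above all elements of the sets $u^l$, to obtain $d^l\in M_\ga$ and a common extension $r'$ of the conditions $\si_{c^ld^l}(r\res B^{c^l})$. Set $\dot{X}^l:=\si_{c^ld^l}(\dot{U}^l)$. Then $\dot{X}^l\in M_\ga$, and for all $l<n$,
$$
r'\Vdash_\ps y^l\in\dot{X}^l\text{ and }\Pat_{d^l}(\dot{X}^l)=E^l.
$$

Let $G'$ be generic for $\ps$ with $r'\in G'$, and interpret names by $G'$ for the rest of the proof. The model $M_\ga[G']$ is elementary in $H(\theta)^{V[G']}$ and contains each $X^l$. Since $\ps$ is c.c.c., $M_\ga[G']\cap\om_1=\de_\ga$.

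Let $a:=\bigcup_{l<n}\ran(y^l)$. There is a function $g:a\to\om_1$ such that $g\circ y^l\in X^l$ for all $l$, namely the identity. Once $a$ is identified with the integer $|a|$, the existence of such a function is a statement about the sets $X^l$ and finitely many integers. By elementarity there is such a $g$ with range contained in $\de_\ga$. In particular, $g(\nu)\neq\nu$ for all $\nu\in a$. Define
$$
f(c^l_m,y^l(m)):=\chi_{d^l_m}\big(g(y^l(m)),y^l(m)\big).
$$
This is well-defined by Lemma \ref{lemma:reflect}(1). For each $l$, the elements $g\circ y^l$ and $y^l$ of $X^l$ realize $\la f(c^l_m,y^l(m)):m\in u^l\ra$ at $d^l$. That sequence therefore belongs to $\Pat_{d^l}(X^l)=E^l$, which proves $(*)$.
\end{proof}

\subsection{Combining the Slices}

Fix $G$ generic for $\ps$. In $V[G]$, use Lemma \ref{lemma:slice} to fix $f:I\times\om_1\to 2$ such that for every $\ga$, $f\res(I\times Z_\ga)$ passes all $\ga$-tests. The values on $I\times\de_0$ are arbitrary. The remaining argument is the one from \cite{ARS}, also used in Section 4 of \cite{GN}, adapted to our setting.

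\begin{lemma}\label{lemma:across} Let $(c,u,\dot{U})$ be a $\ga$-test, and suppose that $y\in U$ has all of its values at least $\de_\ga$. Then $\la f(c_m,y(m)):m\in u\ra\in\Pat_c(U)$.
\end{lemma}
\begin{proof} Fix $d\sim c$ in $M_\ga$, and let $H:=\si_{cd}[G\cap\ps(B^c)]$, which is generic for $\ps(B^d)$. For $\be\geq\ga$, the model $N_\be:=M_\be[H]$ is elementary in $H(\theta)^{V[H]}$, and it contains $U$ and the colorings $(x_{c_m},\chi_{c_m})$ for $m\in u$. Moreover, if $v\seq u$ and $X\in N_\be$ is a set of functions from $v$ to $\om_1$, then there is a $\be$-test $(c,v,\dot{X})$ with $\dot{X}[G]=X$. To obtain it, apply $\si_{dc}$ to a name for $X$ in $M_\be$.

We argue by induction on $|u|$, the case $u=\es$ being trivial. Let $\ep(m):=f(c_m,y(m))$. Let $\be\geq\ga$ be largest such that $y$ takes a value in $Z_\be$, and set $w:=\{m\in u:y(m)\in Z_\be\}$ and $v:=u\bsl w$. Then $y\res v\in M_\be$, and so
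$$
U_1:=\{z:w\to\om_1\mid (y\res v)\cup z\in U\}
$$
belongs to $N_\be$. Since $y\res w\in U_1$ and $f$ passes all $\be$-tests, some $z,z'\in U_1$ realize $\ep\res w$ at $c$.

Choose $n$ so that for each $m\in w$, $n$ settles the pair $z(m),z'(m)$ in the coloring $(x_{c_m},\chi_{c_m})$. Let $O$ be the set of $z^*:w\to\om_1$ such that $x_{c_m}(z^*(m))\res n=x_{c_m}(z(m))\res n$ for all $m\in w$, and define $O'$ in the same way from $z'$. Every pair in $O\times O'$ realizes $\ep\res w$. The sets $O$ and $O'$ are defined from the colorings and finitely many finite sequences, so they belong to $N_\ga$. Hence so does
$$
U_0:=\{y^*:v\to\om_1\mid(\exists z_0\in O)(\exists z_1\in O')\ \ y^*\cup z_0\in U\text{ and }y^*\cup z_1\in U\}.
$$
Since $y\res v\in U_0$, the induction hypothesis gives $y_0,y_1\in U_0$ which realize $\ep\res v$. Choose $z_0\in O$ and $z_1\in O'$ so that $y_0\cup z_0$ and $y_1\cup z_1$ are in $U$. These two functions realize $\ep$.
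\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:preassign}] We view conditions in the product as finite partial functions from $I\times\om_1$ to $\om$. Let $\la q_\al:\al<\om_1\ra$ be distinct conditions. After thinning, we may assume that their domains form a $\Delta$-system, that they agree on the root, and that the rest of the domain of $q_\al$ is listed without repetition as $\la(\eta_m,y_\al(m)):m<k\ra$, where $k\geq 1$ is fixed. We may also assume that the $\eta_m$ do not depend on $\al$, since a finite support product is c.c.c.\ whenever all of its finite subproducts are. Thinning further, we fix $n<\om$ and $\ep\in 2^k$ so that for all $\al$ and all $m,m'<k$:
\begin{enumerate}
\item[(a)] $f(\eta_m,y_\al(m))=\ep(m)$;
\item[(b)] $q_\al(\eta_m,y_\al(m))$ and $x_{\eta_m}(y_\al(m))\res n$ do not depend on $\al$;
\item[(c)] if $m\neq m'$ and $\eta_m=\eta_{m'}$, then $n$ settles $y_\al(m),y_\al(m')$ in $(x_{\eta_m},\chi_{\eta_m})$.
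\end{enumerate}

For $y:k\to\om_1$ and $j<\om$, let $t_j(y):=\la x_{\eta_m}(y(m))\res j:m<k\ra$. Set
$$
t:=\{t_j(y_\al):j<\om,\ \al<\om_1\}\quad\text{and}\quad F:=\{y:k\to\om_1\mid(\forall j)\ t_j(y)\in t\}.
$$
Since $t\seq V_\om$ and $\ps$ is c.c.c., $t$ has a name $\dot{t}$ which involves only countably many coordinates. As $\sy$ is small, there is a configuration $c$ such that $c_m=\eta_m$ for $m<k$ and $\dot{t}$ is a $\ps(B^c)$-name. By Lemma \ref{lemma:count}, there are $\ga<\om_1$ and $d\sim c$ with $d,\si_{cd}(\dot{t})\in M_\ga$. Because $F$ is defined from $t$ and the functions $x_{c_m}$ for $m<k$, there is a $\ga$-test $(c,k,\dot{F})$ with $\dot{F}[G]=F$.

For each $m$ the map $\al\mapsto y_\al(m)$ is injective, so some $y_\al$ has all of its values at least $\de_\ga$. By (a) and Lemma \ref{lemma:across}, two elements $y,y'$ of $F$ realize $\ep$ at $c$. Take $j$ which settles each pair $y(m),y'(m)$ in the corresponding coloring, and take $\al,\be$ with $t_j(y_\al)=t_j(y)$ and $t_j(y_\be)=t_j(y')$. Then $y_\al$ and $y_\be$ realize $\ep$ at $c$, and in particular $\al\neq\be$.

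We check that $q_\al\cup q_\be$ is a condition. The only pairs to consider are of the form $(\eta,y_\al(m))$, $(\eta,y_\be(m'))$, where $\eta=\eta_m=\eta_{m'}$ and the two points receive the same value. If $m=m'$, then the pair has color $\ep(m)$, as required by (a). If $m\neq m'$, then by (b), $q_\al$ takes the same value at $(\eta,y_\al(m))$ and $(\eta,y_\al(m'))$. So by (a), (b), and (c),
$$
\ep(m)=\ep(m')=\chi_\eta(y_\al(m),y_\al(m'))=\chi_\eta(y_\al(m),y_\be(m')).
$$
Thus $q_\al$ and $q_\be$ are compatible.
\end{proof}

\section{Building the Iteration}

\subsection{The Successor Step}

The product in Proposition \ref{prop:preassign} is c.c.c., but appending it may produce a system which is not small. We recover smallness by keeping only part of the new system. There are $\aleph_2$ parts to choose from, and each individual task is accomplished by one of them.

\begin{lemma}\label{lemma:step} Let $\sy$ be a small c.c.c.\ system with domain $D$, and let $E\seq\ka\bsl D$ have size $\ka$. Then there is a sequence $\la\sy^i:i<\om_2\ra$ of small c.c.c.\ extensions of $\sy$, with domains contained in $D\cup E$, which has the following properties.
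\begin{enumerate}
\item For every $\ps_\sy$-name for a coloring, some $\ps_{\sy^i}$ forces that $\om_1$ is a countable union of sets homogeneous for that coloring.
\item For every $\ps_\sy$-name $\dot{\Q}$ for a preorder on $\om_1$ and every $\ps_\sy$-name for an $\om_1$-sequence of dense subsets of $\dot{\Q}$, some $\ps_{\sy^i}$ forces that $\dot{\Q}$ has either an uncountable antichain or a filter meeting these dense sets.
\item For every $\ps_\sy$-name $\dot{\Q}$ for a $\si$-centered preorder on $\om_1$ and every cardinal $\lambda$ with $\aleph_2\leq\lambda<\ka$, there are $i<\om_2$ and a closed $B\seq D$ such that $\dot{\Q}$ is a $\ps(B)$-name and $\sy^i$ has more than $\lambda$ coordinates $\xi$ with $b(\xi)=B$ and $\dot{\Q}_\xi=\dot{\Q}$.
\end{enumerate}
\end{lemma}
\begin{proof} Suppose that $\sy^*$ is any c.c.c.\ extension of $\sy$ with domain contained in $D\cup E$. For a type $\tau^*$, let $\sy^*[\tau^*]$ be the restriction of $\sy^*$ to the closed set
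$$
D\cup\bigcup\{B:(e,B)\text{ is a patch of }\sy^*\text{ of type }\tau^*\}.
$$
This is a small c.c.c.\ extension of $\sy$. By Lemma \ref{lemma:basic}(4) and Covering,
\begin{enumerate}
\item[$(\dagger)$] every $\ps_{\sy^*}$-name for a subset of $\om_1$ is a $\ps_{\sy^*[\tau^*]}$-name for some $\tau^*$.
\end{enumerate}
We will specify at most $\aleph_2$ c.c.c.\ extensions $\sy^*$. Each has at most $\ka$ new coordinates, which we take from $E$. We then let $\la\sy^i:i<\om_2\ra$ list all the resulting systems $\sy^*[\tau^*]$.

First, for each type $\tau$ and name $(\dot{x},\dot{\chi})$ as in Section 3, fix a $\ps_\sy$-name for a function $f$ as in Proposition \ref{prop:preassign}. Let $\sy^*$ be obtained by appending the product from that proposition, with each factor replaced by an isomorphic preorder on $\om_1$. There are at most $\aleph_2$ choices of $\tau$ and $(\dot{x},\dot{\chi})$. Every $\ps_\sy$-name for a coloring is a $\ps(B)$-name for some patch $\eta=(e,B)$, and so it has the form $(\dot{x}_\eta,\dot{\chi}_\eta)$ for one of these choices. The corresponding $\ps_{\sy^*}$ forces that there is a function from $\om_1$ to $\om$ with homogeneous fibers. Applying $(\dagger)$ to a name for this function gives (1).

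Second, let $\sy^*$ be obtained by following $\sy$ with the Solovay-Tennenbaum iteration for $\ma_{\aleph_1}$. That is, we append single coordinates in $\om_2$ successive blocks of length $\ka$, taking unions at limits. In each block we go through the at most $\ka$ names for preorders on $\om_1$ which are available at the start of the block. We append each one, modified so as to be trivial in case it is not c.c.c.\ when its turn comes. Then $\ps_{\sy^*}$ is c.c.c.\ and forces $\ma_{\aleph_1}$. In particular it forces that an antichain or a filter as in (2) exists. Applying $(\dagger)$ to a name for such a set gives (2).

Third, let $\sy^*$ be obtained by appending the product of $\ka$ copies of every $\ps_\sy$-name for a $\si$-centered preorder on $\om_1$, with the same memory used for all copies of a given name. This is c.c.c. Given $\dot{\Q}$ and $\lambda$ as in (3), choose a patch covering each of the $\ka$ new coordinates which carry $\dot{\Q}$. There are at most $\aleph_2\leq\lambda$ types, so more than $\lambda$ of these coordinates receive patches of the same type $\tau^*$. Then $\sy^*[\tau^*]$ witnesses (3).
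\end{proof}

\subsection{Generic Bookkeeping}

There are $\ka$ tasks, and smallness can only be maintained for $\om_2$ stages. A generic choice of the index $i$ at each stage takes care of all the tasks.

\begin{theorem}\label{theorem:fromatlas} Under Assumption \ref{assumption}, there is a cofinality-preserving forcing extension which satisfies (1)--(3) of Theorem \ref{theorem:main}.
\end{theorem}
\begin{proof} Partition $\ka$ into sets $\la E_\al:\al<\om_2\ra$ of size $\ka$. Let $\mathbb{C}$ be the tree of all functions $s:\al\to\om_2$ with $\al<\om_2$, ordered by reverse inclusion. In $V$ we define, for each $s\in\mathbb{C}$, a small c.c.c.\ system $\sy_s$ with domain contained in $\bigcup_{\al\in\dom(s)}E_\al$. Let $\sy_\es$ be the empty system. Given $\sy_s$, let $\la\sy_{s^\frown i}:i<\om_2\ra$ be given by Lemma \ref{lemma:step}, with $E=E_{\dom(s)}$. If $s$ has limit length, let $\sy_s$ be the union of the systems $\sy_{s\res\al}$ for $\al<\dom(s)$. This union is c.c.c.\ by Remark \ref{remark:append}, and it is small because it is a union of at most $\aleph_1$ small systems.

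Let $g:\om_2\to\om_2$ be generic for $\mathbb{C}$. Since $\mathbb{C}$ is ${<}\om_2$-closed and has size $\aleph_2$, it preserves cofinalities and adds no $\om_1$-sequences of elements of $V$. Hence each $\sy_s$ is still c.c.c.\ in $V[g]$, and so is $\sy_g:=\bigcup_{\al<\om_2}\sy_{g\res\al}$. Let $G$ be generic for $\ps_{\sy_g}$ over $V[g]$. Then $V[g][G]$ has the same cofinalities as $V$, and we show that it is the desired model.

Let $G_\al:=G\cap\ps_{\sy_{g\res\al}}$. A $\ps_{\sy_g}$-name for a subset of $\om_1$ has size at most $\aleph_1$, so it belongs to $V$ and is a $\ps_{\sy_{g\res\al}}$-name for some $\al<\om_2$. Thus every subset of $\om_1$ in $V[g][G]$ lies in some $V[G_\al]$.

Now fix $\al$ and an instance in $V$ of one of the clauses (1)--(3) of Lemma \ref{lemma:step} for the system $\sy_{g\res\al}$. It is also an instance for $\sy_s$, whenever $s\supseteq g\res\al$. So the set of $s^\frown i$ such that $s\supseteq g\res\al$ and $\sy_{s^\frown i}$ witnesses this instance is dense below $g\res\al$. This set belongs to $V$. Therefore the instance is witnessed by $\sy_{g\res(\be+1)}$ for some $\be\geq\al$.

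A coloring in $V[g][G]$ lies in some $V[G_\al]$, and so it has a name in $V$ which $\ps_{\sy_{g\res\al}}$ forces to be a coloring. By the previous paragraph and clause (1), $\om_1$ is a countable union of homogeneous sets in some $V[G_{\be+1}]$. Thus $\oca$ holds in $V[g][G]$. In the same way, clause (2) shows that for any c.c.c.\ preorder on $\om_1$ in $V[g][G]$, any $\aleph_1$ dense sets are met by a filter. This gives $\ma_{\aleph_1}$.

Next let $\aleph_2\leq\lambda<\ka$. In $V[g][G]$, let $\Q$ be a c.c.c.\ preorder of size at most $\aleph_1$, and let $\mathcal{D}$ be a family of at most $\lambda$ dense subsets of $\Q$. By duplicating conditions we may assume that the underlying set of $\Q$ is $\om_1$. By $\ma_{\aleph_1}$, $\Q$ is $\si$-centered, and a witness to this lies in some $V[G_\al]$ along with $\Q$. By clause (3), $\sy_g$ has more than $\lambda$ coordinates with a common memory $B$ whose iterand is interpreted as $\Q$. Since $\sy_g$ is c.c.c., there is in $V[g]$ a closed set $B'\supseteq B$ of size at most $\lambda$ such that $\mathcal{D}\in V[g][G\cap\ps(B')]$. Choose one of these coordinates $\xi$ outside $B'$. By Lemma \ref{lemma:basic}(2), $G\cap\ps(B'\cup\{\xi\})$ provides a filter on $\Q$ which is generic over $V[g][G\cap\ps(B')]$. This filter meets every set in $\mathcal{D}$. So $\fa(\lambda,\mathrm{c.c.c.}(\aleph_1))$ holds for all $\lambda<\ka$.

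Applying this to Cohen forcing gives $2^{\aleph_0}\geq\ka$. Conversely, in $V[g]$ the poset $\ps_{\sy_g}$ is c.c.c.\ of size at most $\ka$, and $\ka^{\aleph_1}=\ka$. Hence $2^{\aleph_1}\leq\ka$ in $V[g][G]$.
\end{proof}

\section{Constructing Atlases in $L$}

In this section we assume the $\gch$ and fix a cardinal $\ka\geq\om_2$. Fix a regular $\theta>\ka^{++}$ and a well-ordering $\lhd$ of $H(\theta)$, which we take to be $<_L$ if $V=L$. By a \emph{model} we mean an elementary submodel of $(H(\theta),\in,\lhd)$ which has $\ka$ as an element, has size $\aleph_1$, and is closed under $\om$-sequences. Every model includes $\om_1$, and the intersection of two models is a model. By the $\ch$, every subset of $\ka$ of size at most $\aleph_1$ is contained in a model.

\subsection{Counting Submodels}

We first show that the sets $N\cap\ka$, for $N$ a model, form a cofinal Kurepa family of sets of size $\aleph_1$. For cofinal Kurepa families in general, see \cite{Walks} and \cite{BCLMVV}. We need a family whose members are closed under an infinitary operation, and so we give a direct proof. The case below in which $\de$ is not a cardinal is close to the argument in Section 2.4 of \cite{GN}. The case of singular cardinals uses the lifting argument from the proof of Jensen's Covering Lemma (\cite{DJ}; compare \cite{Magidor}).

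For the latter case we recall two facts of Jensen's fine structure, in the formulation of \cite{SZ}. The $J$-hierarchy is indexed by limit ordinals, and $\rho_n(J_\be)$ is the $n$th projectum, with $\rho_0(J_\be)=\be$. The eventual value $\rho_\om(J_\be)$ is the least $\rho$ such that some subset of $\rho$ is definable with parameters over $J_\be$ and is not in $J_\be$. We write $h_{\mathcal{M}}(X)$ for the hull of $X$ under the canonical $\Sigma_1$ Skolem function of $\mathcal{M}$. Let $\bar{\mathcal{M}}$ be the $n$th standard reduct of $J_{\bar\be}$, which is $J_{\bar\be}$ itself if $n=0$.

\begin{enumerate}
\item[(F1)] (Soundness) $\bar{\mathcal{M}}$ is an amenable, acceptable $J$-structure of height $\rho_n(J_{\bar\be})$, and there is $\bar{q}$ such that $h_{\bar{\mathcal{M}}}(\rho_{n+1}(J_{\bar\be})\cup\{\bar{q}\})$ is all of $\bar{\mathcal{M}}$.
\item[(F2)] (Upward extension of embeddings; see Sections 4 and 5 of \cite{SZ}) Let $\tilde\pi$ be a $\Sigma_1$-elementary embedding of $\bar{\mathcal{M}}$ into an acceptable $J$-structure $\mathcal{M}$. Suppose that $\tilde\pi$ is \emph{strong}, meaning that any rudimentary definition which gives a well-founded relation over $\bar{\mathcal{M}}$ also gives a well-founded relation over $\mathcal{M}$. Then $\mathcal{M}$ is the $n$th reduct of some $J_\be$ with respect to some parameter $p\in J_\be$, and $\tilde\pi$ extends to a $\Sigma_1$-elementary embedding of $J_{\bar\be}$ into $J_\be$.
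\end{enumerate}

\begin{lemma}\label{lemma:kurepa} Suppose that $\ka<\aleph_{\om_1}$ or that $V=L$. Let $N$ be a model. Then for every $\de\leq\ka$, the set $\mathcal{Y}_\de:=\{Y\cap\de:Y\seq N\text{ is a model}\}$ has size at most $\aleph_1$.
\end{lemma}
\begin{proof} We argue by induction on $\de$. The claim is trivial for $\de\leq\om_1$ and at successor steps. If $\cf(\de)=\om$, it follows from the induction hypothesis and the $\ch$. If $N\cap\de$ is bounded in $\de$, then $\mathcal{Y}_\de=\mathcal{Y}_{\de_0}$ for some $\de_0<\de$. So we may assume that $\de>\om_1$ and $\cf(\de)=\om_1$. By the induction hypothesis, at most $\aleph_1$ members of $\mathcal{Y}_\de$ are bounded in $\de$. It remains to count the cofinal ones.

\medskip
\textbf{Case 1:} $\de$ is not a cardinal. Let $\lambda:=|\de|$. Suppose that $Y\cap\de$ and $Y'\cap\de$ are cofinal in $\de$ and that $Y\cap\lambda=Y'\cap\lambda$. Both $Y\cap\de$ and $Y'\cap\de$ are closed under countable suprema, so $Y\cap Y'\cap\de$ is cofinal in $\de$. For each $\al\geq\lambda$ in this intersection, the $\lhd$-least bijection $\varphi:\lambda\to\al$ lies in both models, and so $Y\cap\al=\varphi[Y\cap\lambda]=Y'\cap\al$. Thus $Y\cap\de=Y'\cap\de$. Hence there are at most $|\mathcal{Y}_\lambda|\leq\aleph_1$ cofinal members of $\mathcal{Y}_\de$.

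\medskip
\textbf{Case 2:} $\de$ is a cardinal. Then $\de$ is singular and $\de\geq\aleph_{\om_1}$, so $V=L$. Let $j:N\to L_\ga$ be the transitive collapse, and set $\de':=\ot(N\cap\de)$ and $\nu:=j(\om_2)$. Fix a limit ordinal $\be^*<\om_2$ such that $J_{\be^*}$ contains a surjection from $\om_1$ onto $\nu$. These objects depend only on $N$ and $\de$.

Let $Y\seq N$ be a model with $Y\cap\de$ cofinal in $\de$, and let $\pi:L_{\bar\ga}\to L_\ga$ be the inverse of the collapse of $j[Y]$. Both $L_{\bar\ga}$ and $L_\ga$ are closed under $\om$-sequences, and $\pi$ is elementary and fixes $\om_1$. Set $\bar\de:=\ot(Y\cap\de)$ and $\bar\nu:=\pi^{-1}(\nu)$. Then $\bar\de$ is a limit of cardinals of $L_{\bar\ga}$, so that $L_{\bar\de}=J_{\bar\de}$. Also $\om_1<\bar\nu<\bar\de<\om_2$, and $\pi[\bar\de]=j[Y\cap\de]$ is cofinal in $\de'$.

Since $\bar\de$ is not a cardinal, there is a least $\bar\be\geq\bar\de$ with $\rho_\om(J_{\bar\be})<\bar\de$. By minimality, every subset of an element of $J_{\bar\de}$ which belongs to $J_{\bar\be}$ already belongs to $J_{\bar\de}$. In particular, $J_{\bar\be}$ contains no surjection from $\om_1$ onto $\bar\nu$. Choose $n$ so that
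$$
\bar\al:=\rho_{n+1}(J_{\bar\be})<\bar\de\leq\rho_n(J_{\bar\be}),
$$
and let $\bar{\mathcal{M}}$ and $\bar{q}$ be as in (F1).

Let $\mathcal{M}$ be the usual $\Sigma_0$ ultrapower of $\bar{\mathcal{M}}$ by $\pi\res J_{\bar\de}$. Its elements are the classes $[a,f]$, where $f\in\bar{\mathcal{M}}$ is a function with $\dom(f)\in J_{\bar\de}$ and $a\in\pi(\dom(f))$. For a $\Sigma_0$ formula $\psi$, we have $\mathcal{M}\models\psi([a_0,f_0],\dots,[a_k,f_k])$ iff
\begin{equation}\label{eq:los}
(a_0,\dots,a_k)\in\pi\big(\{(w_0,\dots,w_k):\bar{\mathcal{M}}\models\psi(f_0(w_0),\dots,f_k(w_k))\}\big).
\end{equation}
The set to which $\pi$ is applied here lies in $\bar{\mathcal{M}}$ by amenability, and hence in $J_{\bar\de}$. Constant functions give a cofinal $\Sigma_0$-elementary embedding $\tilde\pi:\bar{\mathcal{M}}\to\mathcal{M}$.

Suppose that $[a_m,f_m]$, for $m<\om$, are elements of $\mathcal{M}$. There are countably many true statements of the form \eqref{eq:los} about them. The sequence of sets to which $\pi$ is applied in these statements belongs to $L_{\bar\ga}$, and $\la a_m:m<\om\ra$ belongs to $L_\ga$. By the elementarity of $\pi$, there are $\bar{a}_m\in\dom(f_m)$ which satisfy all of the same statements with $\pi$ omitted. The map $[a_m,f_m]\mapsto f_m(\bar{a}_m)$ therefore preserves $\Sigma_0$ formulas, and it inverts $\tilde\pi$ on classes of constant functions.

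It follows that $\mathcal{M}$ is well-founded, and we take it to be transitive. Then $\tilde\pi$ extends $\pi\res J_{\bar\de}$. As $\tilde\pi$ is cofinal and $\Sigma_0$-elementary, it is $\Sigma_1$-elementary, and $\mathcal{M}$ is an acceptable $J$-structure. It also follows that $\tilde\pi$ is strong. Indeed, rudimentary relations are uniformly $\Sigma_1$-definable, so an infinite descending chain in such a relation over $\mathcal{M}$, together with its $\Sigma_1$ witnesses, is mapped as above to a descending chain over $\bar{\mathcal{M}}$.

By (F2), $\mathcal{M}$ is the $n$th reduct of some $J_\be$ with respect to some $p\in J_\be$, and $\tilde\pi$ extends to a $\Sigma_1$-elementary embedding of $J_{\bar\be}$ into $J_\be$. So $J_\be$ contains no surjection from $\om_1$ onto $\nu$, and therefore $\be<\be^*$.

Set $q:=\tilde\pi(\bar{q})$ and $\al:=j^{-1}(\pi(\bar\al))$, so that $\al\in N\cap\de$ and $\pi[\bar\al]=j[Y\cap\al]$. By (F1) and $\Sigma_1$-elementarity, $\ran(\tilde\pi)=h_{\mathcal{M}}(\pi[\bar\al]\cup\{q\})$. Since $\pi[\bar\de]$ is cofinal in $\de'$, we have $\ran(\tilde\pi)\cap\de'=\pi[\bar\de]$. Altogether,
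$$
j[Y\cap\de]=\de'\cap h_{\mathcal{M}}\big(j[Y\cap\al]\cup\{q\}\big).
$$
Thus $Y\cap\de$ is determined by $\be<\be^*$, $n<\om$, $p,q\in J_{\be^*}$, $\al\in N\cap\de$, and $Y\cap\al\in\mathcal{Y}_\al$. By the induction hypothesis there are at most $\aleph_1$ possibilities.
\end{proof}

\subsection{The Atlas}

Lemma \ref{lemma:kurepa} will give Counting. For Finiteness we choose representatives of sequences modulo finite changes, a device familiar from the construction of $\om$-J\'onsson algebras (see \cite{GP}). For $z:\om\to\ka$, let $z^*$ be the $\lhd$-least function from $\om$ to $\ka$ which agrees with $z$ at all but finitely many places. If $N$ is a model and $\ran(z)\seq N$, then $z\in N$, and hence $\ran(z^*)\seq N$.

\begin{proposition}\label{prop:atlas} If $\ka<\aleph_{\om_1}$ or $V=L$, then there is an atlas on $\ka$.
\end{proposition}
\begin{proof} Let the charts be all bijections $e:\om_1\to N\cap\ka$, where $N$ is a model. Covering is clear. To each chart $e$ we associate three objects:
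\begin{enumerate}
\item the well-ordering $<_e$ of $\om_1$ given by $s<_e t$ iff $e(s)<e(t)$;
\item the family $\mathcal{F}_e:=\{e^{-1}[N'\cap\ka]:N'\text{ is a model}\}$;
\item the operation $s\mapsto s^e:=e^{-1}\circ(e\circ s)^*$ on functions $s:\om\to\om_1$.
\end{enumerate}
Since the intersection of two models is a model, Lemma \ref{lemma:kurepa} gives $|\mathcal{F}_e|\leq\aleph_1$. Together with the $\ch$, this shows that all three objects lie in $H(\om_2)$, which has size $\aleph_2$. So we may define $\tp$, with values in $\om_2$, in such a way that $\tp(e)$ determines all three.

The overlap $o(e,e')$ is the unique order isomorphism from a member of $\mathcal{F}_e$, ordered by $<_e$, onto a member of $\mathcal{F}_{e'}$, ordered by $<_{e'}$. Once $\tp(e)$ and $\tp(e')$ are fixed, there are at most $\aleph_1$ such maps. This proves Counting.

Suppose that Finiteness fails, as witnessed by $o_n=o(e_n,e_n')\in O_{ij}$ and $v_n=(s(n),t(n))$, where $\tp(e_n)=i$ and $\tp(e'_n)=j$. The sequences $\hat{s}:=s^{e_n}$ and $\hat{t}:=t^{e'_n}$ do not depend on $n$. For each $n$, the sequences $e_n\circ s$ and $e'_n\circ t$ agree at all places above $n$, and therefore
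$$
e_n\circ\hat{s}=(e_n\circ s)^*=(e'_n\circ t)^*=e'_n\circ\hat{t}.
$$
For large enough $n$ we have $\hat{s}(n)=s(n)$ and $\hat{t}(n)=t(n)$. Then $e_n(s(n))=e'_n(t(n))$, which contradicts $v_n\notin o_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}] The $\gch$ holds and $\cf(\ka)\geq\om_2$, so $\ka^{\aleph_1}=\ka$. By Proposition \ref{prop:atlas} there is an atlas on $\ka$. Thus Assumption \ref{assumption} holds, and Theorem \ref{theorem:fromatlas} gives the desired extension.
\end{proof}

\section{The Cofinality of the Continuum}

We close with the proof of Theorem \ref{theorem:cof}, which takes place in $\zfc$. Its first half is the known argument that the continuum is at most the successor of the number of homogeneous sets needed to cover the plane for the coloring below (see \cite{GKKS}).

\begin{proof}[Proof of Theorem \ref{theorem:cof}] Given distinct points $(x,y)$ and $(x',y')$ of $2^\om\times 2^\om$, let $n$ be least with $(x(n),y(n))\neq(x'(n),y'(n))$. Give the pair color $0$ if $x(n)\neq x'(n)$, and color $1$ otherwise. This coloring is continuous, so the closure of a homogeneous set is homogeneous. In a set homogeneous in color $0$ the first coordinate determines the second, and in a set homogeneous in color $1$ the second determines the first.

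Let $\lambda$ be an infinite cardinal with $\lambda^+<2^{\aleph_0}$. We claim that a family $\mathcal{H}$ of at most $\lambda$ homogeneous sets cannot cover $2^\om\times 2^\om$. Fix $A\seq 2^\om$ of size $\lambda^+$. The members of $\mathcal{H}$ of color $0$ contain at most $\lambda^+$ points of $A\times 2^\om$ in total, so they all miss $A\times\{y\}$ for some $y$. The members of color $1$ contain at most $\lambda$ points of $A\times\{y\}$ in total. This proves the claim.

Now assume $\oca$, and suppose that $\cf(2^{\aleph_0})<\om_2$. By K\"onig's theorem the cofinality is $\om_1$. Since $\oca$ refutes the $\ch$, $2^{\aleph_0}$ is singular, and hence a limit cardinal. There are $2^{\aleph_0}$ countable families of closed homogeneous sets. Write the collection of these families as an increasing union $\bigcup_{i<\om_1}\mathcal{C}_i$, where $|\mathcal{C}_i|<2^{\aleph_0}$. By the claim, and since singletons are homogeneous, we can recursively choose distinct points $z_i$, for $i<\om_1$, such that $z_i$ is not covered by any family in $\mathcal{C}_i$. By $\oca$, the set $\{z_i:i<\om_1\}$ is a countable union of homogeneous sets. Their closures form a family which belongs to some $\mathcal{C}_i$ and covers $z_i$, a contradiction.
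\end{proof}

\begin{thebibliography}{99}

\bibitem{ARS} U. Abraham, M. Rubin, and S. Shelah, \emph{On the consistency of some partition theorems for continuous colorings, and the structure of $\aleph_1$-dense real order types}, Ann. Pure Appl. Logic \textbf{29} (1985), 123--206.

\bibitem{AS} U. Avraham and S. Shelah, \emph{Martin's axiom does not imply that every two $\aleph_1$-dense sets of reals are isomorphic}, Israel J. Math. \textbf{38} (1981), 161--176.

\bibitem{BCLMVV} D. Basak, M. Casarosa, C. Lambie-Hanson, P. Marun, B. Veli\v{c}kovi\'c, and A. Vignati, \emph{Higher derived limits, Kurepa families and Chang's Conjecture}, preprint, arXiv:2611.18011 (2026).

\bibitem{DJ} K. J. Devlin and R. B. Jensen, \emph{Marginalia to a theorem of Silver}, Logic Conference (Kiel, 1974), Lecture Notes in Math. 499, Springer, 1975, 115--142.

\bibitem{GP} F. Galvin and K. Prikry, \emph{Infinitary Jonsson algebras and partition relations}, Algebra Universalis \textbf{6} (1976), 367--376.

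\bibitem{GKKS} S. Geschke, M. Kojman, W. Kubi\'s, and R. Schipperus, \emph{Convex decompositions in the plane and continuous pair colorings of the irrationals}, Israel J. Math. \textbf{131} (2002), 285--317.

\bibitem{GN} T. Gilton and I. Neeman, \emph{Abraham-Rubin-Shelah open colorings and a large continuum}, J. Math. Log. \textbf{22} (2022); arXiv:1904.10516.

\bibitem{Magidor} M. Magidor, \emph{Representing sets of ordinals as countable unions of sets in the core model}, Trans. Amer. Math. Soc. \textbf{317} (1990), 91--126.

\bibitem{Moore} J. T. Moore, \emph{Open colorings, the continuum and the second uncountable cardinal}, Proc. Amer. Math. Soc. \textbf{130} (2002), 2753--2759.

\bibitem{Neeman} I. Neeman, \emph{Todorcevic open coloring axiom for spaces smaller than the continuum}, preprint.

\bibitem{SZ} R. Schindler and M. Zeman, \emph{Fine structure}, Handbook of Set Theory (M. Foreman and A. Kanamori, eds.), Springer, 2010, 605--656.

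\bibitem{Shelah} S. Shelah, \emph{Covering of the null ideal may have countable cofinality}, Fund. Math. \textbf{166} (2000), 109--136.

\bibitem{Todorcevic} S. Todor\v{c}evi\'c, \emph{Partition Problems in Topology}, Contemp. Math. 84, Amer. Math. Soc., 1989.

\bibitem{Walks} S. Todor\v{c}evi\'c, \emph{Walks on Ordinals and Their Characteristics}, Progr. Math. 263, Birkh\"auser, 2007.

\end{thebibliography}

\end{document}
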